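\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{enonce}{\medskipamount}{\medskipamount}{\itshape}{}{\scshape}{ ---}{.5em}{}
\theoremstyle{enonce}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{demo}{\noindent\textsc{Proof} ---\ }{\ \textbf{Q.E.D.}\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\diag}{diag}

\title{The direct extension theorem for infinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

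\begin{document}
\maketitle

\begin{abstract}
\emph{Ayoub proved that, for finite groups, every extension $1\to H\to H\times K\to K\to 1$ is direct. We find what becomes of this theorem in a class containing all finitely generated linear groups. Such an extension is always direct on a subgroup of finite index, and it is direct if and only if the center of $H\times K$ maps onto that of $K$. The theorem holds for a given $K$ and all $H$ if and only if the center of $K$ has finite image in $K/K'$. We also prove it for all groups with finitely many normal endomorphisms. It fails, even up to finite index, for finitely generated residually finite groups and for finitely presented groups. The last counter-example comes from a non-trivial finitely presented group isomorphic to its direct square.}
\end{abstract}

\tableofcontents

\bigskip

NOTATIONS:
\begin{itemize}
\item $x^y=y^{-1}xy$ \emph{and} $[x,y]=x^{-1}x^y$
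\item $\ZZ(X)$, $X'$, $X^{\ab}$: \emph{the center, derived group and abelianization of a group $X$}
\item $C_G(N)$: \emph{the centralizer of $N$ in $G$}
\item $\wh X$: \emph{the profinite completion of $X$}
\item $J(X)$: \emph{the abelian group $\Hom(X,\ZZ(X))$}
\item $S(X)$: \emph{the image of $\ZZ(X)$ in $X^{\ab}$}
\item $\rk$: \emph{the torsion-free rank of an abelian group}
\end{itemize}

\section{Statement of the theorems}

An extension $1\to H\to G\to K\to 1$ is \emph{direct} if the image of $H$ is a direct factor of $G$. Ayoub \cite{A} showed that this is automatic when $G$ is finite and abstractly isomorphic to $H\times K$. Goldstein and Guralnick \cite{GG} extended his theorem to finitely generated profinite groups, and Nikolov and Segal \cite{NS} to virtually polycyclic groups. We know of no more general result. One obstacle is that a normal subgroup can become a direct factor in the profinite completion without being a direct factor of any subgroup of finite index \cite{NS,B}. We get past it with the following condition.

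\begin{definition}
A group $X$ is narrow if the number of factors is bounded in the decompositions $X'=U_1\times\dots\times U_n$ with $1\neq U_i\unlhd X$. We write $\CC$ for the class of finitely generated, residually finite, narrow groups.
\end{definition}

The class $\CC$ contains every finitely generated linear group, over any field, and every finitely generated group which is residually finite and residually soluble (proposition \ref{narrow}). Our main result is the following.

\begin{theorem}\label{main}
Let $H,K\in\CC$, and let $1\to H\to G\to K\to1$ be an extension with $G\simeq H\times K$.
\begin{enumerate}
\item The image of $H$ is a direct factor of a subgroup of finite index of $G$ which contains $G'$.
\item The extension is direct if and only if $\ZZ(G)\to\ZZ(K)$ is onto.
\item The extension is direct if $S(K)$ is finite, or if $H/H'\ZZ(H)$ is finite, or if $H$ is virtually polycyclic.
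\end{enumerate}
\end{theorem}

The last case contains the theorems of Ayoub and of Nikolov and Segal, and it leaves $K\in\CC$ arbitrary. The condition on $K$ in point 3 is the exact one:

\begin{theorem}\label{iff}
Let $K\in\CC$. The extensions $1\to H\to H\times K\to K\to1$ with $H\in\CC$ are all direct if and only if $S(K)$ is finite. If $S(K)$ is infinite, for instance if $K=\Z$, there is a non-direct one with $H$ finitely presented, metabelian and linear over $\mathbb{Q}$.
\end{theorem}

The next result assumes neither finite generation nor residual finiteness. Its proof is also a short proof of Ayoub's theorem.

\begin{theorem}\label{finite}
Let $G\simeq H\times K$ be a direct product of finitely many directly indecomposable groups, with $\Hom(G,\ZZ(G))$ finite. Then every extension $1\to H\to G\to K\to1$ is direct.
\end{theorem}

The group $\Hom(G,\ZZ(G))$ is finite, for example, when $G$ is perfect, or centerless, or finitely generated with finite center. Theorem \ref{iff} with $K=\Z$ shows that this hypothesis is needed. The other hypothesis of theorem \ref{finite} is needed too, and so is narrowness in theorem \ref{main}:

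\begin{theorem}\label{counter}
There are groups $G$, with a normal subgroup $N$ such that $G\simeq N\times G/N$ and $NC_G(N)$ has infinite index, of each of the following kinds:
\begin{enumerate}
\item $G$ is finitely generated, residually finite and centerless;
\item $G$ is finitely presented and perfect.
\end{enumerate}
In particular, $N$ is not a direct factor of any subgroup of finite index.
\end{theorem}

For point 2 we construct \emph{a non-trivial finitely presented group isomorphic to its direct square} (proposition \ref{square}). The existence of such a group is problem (FP2) of \cite{BMS}, and we know of no earlier solution.

In sections 2 to 5 we use the following form of the hypothesis: $N\unlhd G$, the quotient map is $\pi:G\to Q=G/N$, and $G\simeq N\times Q$.

\section{Some preliminary general results}

\subsection{Normal endomorphisms}

An endomorphism $\phi$ of $X$ is \emph{normal} if $\phi(x^y)=\phi(x)^y$ for all $x,y$. These maps are the classical tool in the proof of the Remak-Krull-Schmidt theorem. Let $E(X)$ be the set of them, and $B(X)$ the set of their restrictions to $X'$. We write $1$ for the identity map and $0$ for the trivial map. If $\phi\in E(X)$ and $\zeta\in J(X)$, the map $\phi+\zeta:x\mapsto\phi(x)\zeta(x)$ lies in $E(X)$.

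\begin{lemma}\label{normal}
Let $\phi,\psi\in E(X)$.
\begin{enumerate}
\item $\phi[x,y]=[\phi x,y]=[x,\phi y]$. The elements of $B(X)$ are pairwise commuting idempotents.
\item $\phi$ and $\psi$ agree on $X'$ if and only if $\phi\in\psi+J(X)$.
\item If $X=X_1\times X_2$, the components $X_i\to X_j$ of $\phi$ with $i\neq j$ take central values, and the other two are normal endomorphisms $\phi_1,\phi_2$. Hence $\phi=\phi_1\times\phi_2$ on $X'$, and $B(X)=B(X_1)\times B(X_2)$.
\end{enumerate}
\end{lemma}

\begin{demo}
Apply $\phi$ to $[x,y]=x^{-1}x^y=(y^{-1})^xy$ to get the formula of point 1. It gives $\phi\psi[x,y]=[\phi x,\psi y]=\psi\phi[x,y]$ and $\phi^2[x,y]=[\phi x,\phi y]=\phi[x,y]$.

By the same formula, $\phi$ and $\psi$ agree on $X'$ exactly when $\psi(x)^{-1}\phi(x)$ is central for every $x$. In that case it is a homomorphism in $x$. This is point 2.

For point 3, note that $\phi(x)^y=\phi(x^y)=\phi(x)$ when $x\in X_i$, $y\in X_j$ and $i\ne j$.
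\end{demo}

\begin{lemma}\label{idem}
Let $\eps,\eta$ be commuting idempotent endomorphisms of a group $X$ which preserve a normal subgroup $M$. If they agree on $M$ and on $X/M$, they are equal.
\end{lemma}

\begin{demo}
If $\eta(x)=1$, then $\eps(x)\in M$, so $\eps(x)=\eps\eps(x)=\eta\eps(x)=\eps\eta(x)=1$. Taking $x=y\eta(y)^{-1}$ gives $\eps=\eps\eta$. By symmetry $\eta=\eta\eps$.
\end{demo}

\subsection{A criterion for $N$ to be a direct factor}

Let $\phi\in E(G)$. Since $[\phi n,g]=[n,\phi g]\in N$ for $n\in N$ and $g\in G$, the map $\pi\phi|_N$ belongs to $\Hom(N,\ZZ(Q))$. It is trivial exactly when $\phi$ preserves $N$, and then $\phi$ induces $\phi_N\in E(N)$ and $\phi_Q\in E(Q)$. In particular we have homomorphisms
$$\alpha:J(G)\to\Hom(N,\ZZ(Q)),\quad\zeta\mapsto\pi\zeta|_N,\qquad\qquad
\beta:\ker\alpha\to J(N)\times J(Q),\quad\zeta\mapsto(\zeta_N,\zeta_Q).$$

\begin{proposition}\label{crit}
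Assume that $G\simeq N\times Q$, that $B(G)$ is finite, and that $\alpha$ and $\beta$ are onto. Then $N$ is a direct factor of $G$.
\end{proposition}

\begin{demo}
As $\alpha$ is onto, every element of $B(G)$ is the restriction of some $\phi\in E(G)$ which preserves $N$. Restricting $\phi_N$ to $N'$ and $\phi_Q$ to $Q'$ gives a well-defined map $B(G)\to B(N)\times B(Q)$.

Suppose that $\phi$ and $\psi$ preserve $N$ and give the same pair. By lemma \ref{normal} and the surjectivity of $\beta$, we can add an element of $\ker\alpha$ to $\psi$ so that $\phi_N=\psi_N$ and $\phi_Q=\psi_Q$. Lemma \ref{idem}, applied to $G'$ and $N\cap G'$, then shows that $\phi$ and $\psi$ agree on $G'$. So our map is injective. It is bijective because $G\simeq N\times Q$ gives $|B(G)|=|B(N)|\,|B(Q)|$.

Take $\phi$ giving the pair $(1,0)$. Using $\beta$ again, we arrange that $\phi_N=1$ and $\phi_Q=0$. Then $\phi$ is a retraction of $G$ onto $N$, and $G=N\times\ker\phi$.
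\end{demo}

\subsection{Narrow groups}

\begin{lemma}\label{bool}
Let $X$ be narrow. Any set of pairwise commuting idempotent endomorphisms of $X'$ which commute with conjugation by $X$ is finite. In particular $B(X)$ is finite.
\end{lemma}

\begin{demo}
Each such endomorphism splits $X'$ as the direct product of its kernel and its image, both normal in $X$. For $k$ commuting ones, these decompositions have a common refinement in which each endomorphism is the projection onto a partial product. If the refinement has $n$ non-trivial factors, then $k\leq2^n$.
\end{demo}

\begin{proposition}\label{narrow}
A finitely generated group which is linear or residually soluble is narrow.
\end{proposition}

\begin{demo}
Let $X'=U_1\times\dots\times U_n$ with $1\neq U_i\unlhd X$. Then $X'/X''=\bigoplus U_i^{\ab}$ is a finitely generated module over the noetherian ring $\Z[X^{\ab}]$. Its uniform dimension is finite, and bounds the number of $U_i$ which are not perfect.

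If $X$ is residually soluble, no $U_i$ is perfect. If $X\leq GL_d(F)$ and $U_1,\dots,U_k$ are perfect, the centralizers of the groups $U_1\cdots U_i$, $i\le k$, in the matrix algebra form a strictly decreasing chain of subspaces. So $k\leq d^2$.
\end{demo}

Finitely generated linear groups are residually finite by Mal'cev's theorem, so they lie in $\CC$. This includes the virtually polycyclic groups, which are linear by the Auslander-Swan theorem.

\section{The case where $\Hom(G,\ZZ(G))$ is finite}

We prove theorem \ref{finite} by checking the hypotheses of proposition \ref{crit}. Counting homomorphisms is a familiar way to prove the corresponding statement for modules, which is due to Miyata \cite{Mi}.

\medskip

\begin{demo}
Let $X$ be an indecomposable direct factor of $G$, and let $\phi\in E(X)$. By lemma \ref{normal}, all positive powers of $\phi$ lie in the finite set $\phi+J(X)$, so one of them is idempotent. A normal idempotent is a projection onto a direct factor, so this power is $0$ or $1$. Thus $|B(X)|\leq2$, and $B(G)$ is finite.

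The isomorphism $G\simeq N\times Q$ gives
$$|J(G)|=|\Hom(N,\ZZ(Q))|\cdot|J(N)\times J(Q)|\cdot|\Hom(Q,\ZZ(N))|.$$
On the other hand, $|J(G)|=|\operatorname{im}\alpha|\cdot|\operatorname{im}\beta|\cdot|\ker\beta|$, and $\ker\beta=\Hom(Q,N\cap\ZZ(G))$ is contained in $\Hom(Q,\ZZ(N))$. Comparing the two products, we see that $\alpha$ and $\beta$ are onto.
\end{demo}

\section{Lemmas on the profinite completion}

In this section and the next, $N$ and $Q$ belong to $\CC$ and $G\simeq N\times Q$. The first lemma is in substance the theorem of \cite{GG}.

\begin{lemma}\label{prof}
There is an isomorphism $\wh G\simeq\wh N\times\wh Q$ under which $N$ becomes $N\times1$ and $\pi$ becomes the second projection. The sequence $0\to N^{\ab}\to G^{\ab}\to Q^{\ab}\to0$ is split exact, so $N\cap G'=N'$.
\end{lemma}

\begin{demo}
For a finitely generated group $X$, let $X_m$ be its largest quotient in the variety generated by the symmetric group of degree $m$. It is finite, and $\wh X=\varprojlim X_m$. The sequence $N_m\to G_m\to Q_m\to1$ is exact and $G_m\simeq N_m\times Q_m$. Comparing orders, $N_m\to G_m$ is injective. By theorem \ref{finite} it has a retraction. These retractions form an inverse system of non-empty finite sets. A point of the limit is a retraction $\wh G\to\wh N$, which together with $\wh\pi$ gives the isomorphism.

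It follows that every homomorphism from $N$ to a finite cyclic group extends to $G$. So $N^{\ab}\to G^{\ab}$ is injective with pure image. It splits because $Q^{\ab}$ is finitely generated.
\end{demo}

From now on we regard $G$ as a dense subgroup of $\wh N\times\wh Q$. As $Q$ is residually finite, $G\cap(\wh N\times1)=N$.

For $X$ residually finite, let $B^*(X)$ be the set of restrictions to $X'$ of those continuous normal endomorphisms of $\wh X$ which preserve $X'$. By lemmas \ref{normal} and \ref{bool}, this set is finite when $X$ is narrow, and $B^*(X_1\times X_2)=B^*(X_1)\times B^*(X_2)$. Hence
$$|B^*(G)|=|B^*(N)|\,|B^*(Q)|<\infty.$$

\begin{lemma}\label{derived}
Each $\eps\in B^*(G)$ induces elements $\eps_1\in B^*(N)$ and $\eps_2\in B^*(Q)$, and $\eps\mapsto(\eps_1,\eps_2)$ is a bijection onto $B^*(N)\times B^*(Q)$. Moreover $G'=N'\times Q'$ inside $\wh N\times\wh Q$.
\end{lemma}

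\begin{demo}
Let $\eps$ be the restriction of $\phi\in E(\wh G)$. On $G'$ we have $\phi=\phi_1\times\phi_2$, where $\phi_1\in E(\wh N)$ and $\phi_2\in E(\wh Q)$ are continuous. Then $\phi_1(N')\subseteq G'\cap\wh N=N'$ and $\phi_2(Q')=\pi\phi(G')\subseteq Q'$. This defines $\eps_1$ and $\eps_2$. The map $\eps\mapsto(\eps_1,\eps_2)$ is injective by lemma \ref{idem}, hence bijective by the count above.

Now take $\eps$ corresponding to $(1,0)$. Then $\phi_2$ is trivial on $Q'$, and $\phi_1$ is the identity on the closure of $N'$, which contains the first projection of $G'$. So $\eps(a,b)=(a,1)$ for all $(a,b)\in G'$. Therefore $a\in N'$ and $(1,b)\in G'$.
\end{demo}

We record two consequences. The first is that
\begin{equation}\label{red}
\text{if $(a,b)\in G$ and $b\in Q'$, then $a\in N$ and $(a,b)\equiv(a,1) \bmod G'$.}
\end{equation}
The second uses $\ZZ(X)=X\cap\ZZ(\wh X)$, which holds for every residually finite $X$:
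\begin{equation}\label{cen}
\ZZ(N)\times(\ZZ(Q)\cap Q')\subseteq\ZZ(G).
\end{equation}

For $\eps\in B^*(X)$, put
$$\ZZ_\eps(X)=\{x\in X:\ \eps[x,y]=1\text{ for all }y\in X\}.$$
If $\eps$ is the restriction of $\phi$, this is the subgroup $X\cap\phi^{-1}(\ZZ(\wh X))$. Let $S_\eps(X)$ be its image in $X^{\ab}$. Thus $S_1(X)=S(X)$ and $S_0(X)=X^{\ab}$.

\begin{lemma}\label{rank}
For every $\eps\in B^*(G)$, the sequence $0\to S_{\eps_1}(N)\to S_\eps(G)\to S_{\eps_2}(Q)$ is exact, and its last map has finite cokernel.
\end{lemma}

\begin{demo}
An element $(a,b)$ of $G$ lies in $\ZZ_\eps(G)$ if and only if $\phi_1(a)\in\ZZ(\wh N)$ and $\phi_2(b)\in\ZZ(\wh Q)$. Exactness follows from this, from (\ref{red}) and from the injectivity of $N^{\ab}\to G^{\ab}$. In particular
$$\rk S_\eps(G)\leq\rk S_{\eps_1}(N)+\rk S_{\eps_2}(Q).$$
Sum these inequalities over all $\eps$. The sum on the left depends only on the isomorphism class of $G$. By lemma \ref{derived}, the sum on the right is the same invariant computed for $N\times Q$. The two sums are therefore equal, and so every one of the inequalities is an equality.
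\end{demo}

Taking $\eps=1$, we get an exact sequence
\begin{equation}\label{F}
0\to S(N)\to S(G)\to S(Q)\to F\to0
\end{equation}
with $F$ finite. By (\ref{cen}), the map $\ZZ(G)\to\ZZ(Q)$ is onto if and only if $F=0$.

\begin{lemma}\label{torsion}
If $z\in\ZZ(Q)$ and $z^m=1$ with $m\geq1$, then $z$ has a preimage $g\in\ZZ(G)$ with $g^m=1$.
\end{lemma}

\begin{demo}
Let $T(X)$ be the image in $X^{\ab}$ of $\{x\in\ZZ(X):x^m=1\}$. The group $T(G)$ is finite, of order $|T(N)|\,|T(Q)|$. By (\ref{red}), the kernel of $T(G)\to T(Q)$ lies in $T(N)$, so this map is onto. Hence $z=c\,\pi(h)$ with $h\in\ZZ(G)$, $h^m=1$ and $c\in Q'$. Then $c$ is central and $c^m=1$. By (\ref{cen}) we may take $g=(1,c)h$.
\end{demo}

\section{The proof of the main theorem}

We take the three points of theorem \ref{main} in turn.

\begin{proposition}
$N$ is a direct factor of a subgroup of finite index of $G$ which contains $G'$.
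\end{proposition}

\begin{demo}
Let $C=C_G(N)=G\cap(\ZZ(\wh N)\times\wh Q)$. This is $\ZZ_\eps(G)$ for $(\eps_1,\eps_2)=(1,0)$. By lemma \ref{rank}, the image of $C$ in $Q^{\ab}$ has finite index. By lemma \ref{derived}, $C$ contains $Q'=1\times Q'$, and $C/Q'$ is abelian.

Choose a free abelian subgroup of finite index in the image of $C$ in $Q^{\ab}$, and lift it isomorphically to a subgroup $L/Q'$ of $C/Q'$. Then $\pi$ is injective on $L$, and $\pi(L)$ has finite index in $Q$. So $NL=N\times L$ has finite index in $G$, and it contains $N'\times Q'=G'$.
\end{demo}

\begin{proposition}\label{center}
$N$ is a direct factor of $G$ if and only if $\ZZ(G)\to\ZZ(Q)$ is onto.
\end{proposition}

\begin{demo}
The condition is clearly necessary. Assume that it holds. By lemma \ref{torsion}, every homomorphism from a finitely generated abelian group to $\ZZ(Q)$ then lifts to $\ZZ(G)$. Fix a splitting $G^{\ab}=N^{\ab}\oplus Q^{\ab}$.

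An element of $\Hom(N,\ZZ(Q))$ lifts to a map $N^{\ab}\to\ZZ(G)$, which extends to $G^{\ab}$. So $\alpha$ is onto. Given $(\mu,\nu)\in J(N)\times J(Q)$, define $\zeta$ to be $\mu$ on $N^{\ab}$ and a lift of $\nu$ on $Q^{\ab}$. By (\ref{cen}), $\zeta$ takes values in $\ZZ(G)$, and $\beta(\zeta)=(\mu,\nu)$. Finally $|B(G)|=|B(N)|\,|B(Q)|$ is finite by lemma \ref{bool}. Proposition \ref{crit} applies.
\end{demo}

For the third point, let $X$ be finitely generated. Let $\wh S(X)$ be the image of $\ZZ(\wh X)$ in $\wh{X^{\ab}}$. It contains the closure $\overline{S(X)}$, and we put $Y(X)=\wh S(X)/\overline{S(X)}$. This is a finitely generated profinite abelian group, and it is finite if $X/X'\ZZ(X)$ is finite. If $X$ is virtually polycyclic, then $\ZZ(\wh X)$ is the closure of $\ZZ(X)$ by \cite[\S2]{RSZ}, so $Y(X)=0$. Point 3 is therefore contained in the following statement.

\begin{proposition}
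If $S(Q)$ or $Y(N)$ is finite, then $N$ is a direct factor of $G$.
\end{proposition}

\begin{demo}
By proposition \ref{center}, it is enough to show that $F=0$ in (\ref{F}).

Suppose that $S(Q)$ is finite, and let $k$ be the order of the torsion subgroup of $S(N)$. The torsion subgroup of $S(G)\simeq S(N)\times S(Q)$ has order $k\,|S(Q)|$. By (\ref{F}), this order is at most $k\,|S(Q)|/|F|$. So $F=0$.

Suppose now that $Y(N)$ is finite. By lemma \ref{prof}, the sequence $0\to\wh S(N)\to\wh S(G)\to\wh S(Q)\to0$ is exact. Completing (\ref{F}) gives an exact sequence $0\to\overline{S(N)}\to\overline{S(G)}\to\overline{S(Q)}\to F\to0$. Passing to the quotients, we find that $Y(N)\to Y(G)$ is injective, that $Y(G)\to Y(Q)$ is onto, and that the kernel $W$ of the latter map satisfies $W/Y(N)\simeq F$.

Choose $m$ such that the finite group $W$ embeds in $Y(G)/mY(G)$. Since $Y(G)\simeq Y(N)\times Y(Q)$, the surjection $Y(G)/mY(G)\to Y(Q)/mY(Q)$ of finite groups has a kernel of order $|Y(N)/mY(N)|$. Hence $|Y(N)|\,|F|=|W|\leq|Y(N)|$, and $F=0$.
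\end{demo}

This completes the proof of theorem \ref{main}.

\section{Counter-examples and additional remarks}

\subsection{A metabelian counter-example}

We finish the proof of theorem \ref{iff}. If $S(K)$ is finite, theorem \ref{main} applies. Otherwise there are $z\in\ZZ(K)$ and $\chi:K\to\Z$ with $\chi(z)>0$. Put $d=\chi(z)+1$, and let $H$ be the group of affine maps of $\mathbb{Q}^2$ of the form
$$h:v\mapsto d^{\,i}\begin{pmatrix}1&j\\0&1\end{pmatrix}v+w,\qquad i,j\in\Z,\quad w\in\Z[1/d]^2.$$
It is metabelian and linear. It is finitely presented, being an ascending HNN extension of the polycyclic group $\Z^2\rtimes\Z$.

The map $\sigma(h)=j$ is a homomorphism onto $\Z$. Conjugation by $\diag(d,1)$ carries $H$ onto its subgroup $H_d=\sigma^{-1}(d\Z)$. The centralizer of $H_d$ in $H$ is trivial, because $H_d$ contains the translations and the map $v\mapsto dv$. Now define
$$\pi:G=H\times K\to K,\qquad\pi(h,x)=z^{\sigma(h)+\chi(x)}x.$$
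This is a homomorphism. It is onto because its image contains $z$. Its kernel is
$$N=\{(h,z^k):\sigma(h)=-dk\}\simeq H_d\simeq H.$$
We have $C_G(N)=1\times K$, so $NC_G(N)=H_d\times K$ has index $d\geq2$. Thus $N$ is not a direct factor.

\subsection{A residually finite counter-example with trivial center}

We prove point 1 of theorem \ref{counter}. We combine a shift of infinitely many direct factors, in the spirit of \cite{TJ,Me}, with an outer automorphism which finite quotients do not detect, as in \cite{NS}.

\medskip
\noindent\emph{A ring.} For $n\geq2$, let $A_n=\operatorname{End}((\Z^2)^{\otimes n})$. Let $t_n$ permute the tensor factors cyclically. Let $x_n$ and $y_n$ act on the first factor by $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $A\subseteq\prod_nA_n$ be the ring generated by the sequences $x,y^{\pm1},t^{\pm1}$. The element $w=x-yxy^{-1}$ satisfies $w^2=1$.

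Let $\lambda$ be the central sequence $(n\cdot1)_n$, and put $\tilde A=A[\lambda]$. Each element of $A$ is a sequence of matrices of bounded operator norm, so $k\lambda\notin A$ for $k\neq0$.

\medskip
\noindent\emph{A group $P$.} Divide $\{1,\dots,8\}$ into the ordered blocks $\{1\},\{2,3,4\},\{5\},\{6,7,8\}$. Let $P\leq GL_8(\tilde A)$ be generated by the elementary matrices $e_{ij}(r)$ for which the block of $i$ does not come after that of $j$, where $r\in A$ if $j\leq5$ and $r\in\tilde A$ if $j\geq6$. Let $P_n$ be the image of $P$ in $GL_8(A_n)$, and put $\tau=e_{15}(\lambda)$. We need three facts.
\begin{enumerate}
\item \emph{$P$ is finitely generated, and is the normal closure of $e_{23}(w)$ and $e_{67}(w)$.} We use $[e_{ik}(r),e_{kj}(r')]=e_{ij}(rr')$. The two elementary groups $E_3(A)$ and $E_3(\tilde A)$ on the diagonal are finitely generated, and they are normally generated by these two elements since $w$ is a unit. By the same identity, they generate $P$ together with the allowed $e_{ij}(1)$, and their normal closure is $P$.
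\item \emph{$\tau$ normalizes $P$, and $\tau^k\notin P$ for $k\neq0$.} Indeed $\tau^{\pm1}$ commutes with every generator except the $e_{5j}(r)$ with $j\geq6$, and for those the commutator is $e_{1j}(\pm\lambda r)\in P$. The $(1,5)$ entry of an element of $P$ lies in $A$.
\item \emph{$\ZZ(P_n)=1$.} A matrix commuting with $e_{87}(1)$ and with all $e_{ij}(1)$, $i<j$, is scalar, and the $(1,1)$ entry of an element of $P_n$ is $1$.
\end{enumerate}
For a unit $r$ of $A$, the matrix $D(r)=\diag(1,r,r,r^{-2},1,r,r,r^{-2})$ lies in $P$ by Whitehead's lemma. Put $v=D(y)$ and $\theta=D(t)e_{15}(1)$. Then
$$\theta_n^{\,n}=\tau_n\qquad\text{and}\qquad\theta^jv\theta^{-j}=D(t^jyt^{-j}).$$
Let $u$ be $e_{23}(x)$ or $e_{67}(x)$. Then $u_n$ commutes with $\theta_n^jv_n\theta_n^{-j}$ whenever $n\nmid j$, while $uvu^{-1}v^{-1}$ is $e_{23}(w)$ or $e_{67}(w)$.

\medskip
\noindent\emph{The group $G$.} Let $\Omega=\prod_{n\geq2}\prod_{j=1}^nP_n$. We call the coordinates $(n,1)$ the first column, and the coordinates $(n,n)$ the last column. Define $\Delta:P\to\Omega$ and $s\in\Omega$ by $\Delta(p)_{n,j}=p_n$ and $s_{n,j}=\theta_n^{\,j}$. Put
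$$G=\langle\Delta(P),s\rangle.$$
This group is finitely generated. It is residually finite, since each $P_n$ is linear over $\Z$. It is centerless by fact 3.

The commutator of $\Delta(u)$ with $s\Delta(\theta^{-1}v\theta)s^{-1}$ is supported on the first column, and its commutator with $s\Delta(v)s^{-1}$ is supported on the last column. Conjugating by $\Delta(P)$ and using fact 1, we find that $G$ contains the copies $P_{\rm first}$ and $P_{\rm last}$ of $P$ supported on these two columns.

The projection of $G$ to the first column is $P$. Hence $G\simeq P\times K$, where $K$ is the image of $G$ when the first column is deleted. So $K$ is generated by the diagonal copy of $P$ and by $(\theta_n^{\,j})_{2\leq j\leq n}$. Multiply the latter generator by the diagonal element $\theta^{-1}$ and renumber the coordinates. This identifies $K$ with the image of $G$ when the \emph{last} column is deleted. In other words $K\simeq G/N$, where $N$ consists of the elements of $G$ supported on the last column.

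We claim that $N=P_{\rm last}$. Write $g\in G$ as a word in $\Delta(P)$ and $s$, with exponent sum $k$ in $s$. The sequences $(s_{n,n})_n$ and $(s_{n,n-1})_n$ are $\tau$ and $\tau\theta^{-1}$. By fact 2, both $(g_{n,n})_n$ and $(g_{n,n-1})_n$ lie in $P\tau^k$. If $g\in N$, the second one is trivial, so $k=0$ and $g\in P_{\rm last}$.

We have shown that $G\simeq N\times G/N$. By fact 3, $C_G(N)$ is the kernel of the projection to the last column. Therefore $G/NC_G(N)\simeq P\langle\tau\rangle/P\simeq\Z$.

\subsection{A finitely presented counter-example}

Finitely generated groups isomorphic to their direct square were found by Tyrer Jones \cite{TJ} and Meier \cite{Me}. Baumslag and Miller \cite{BM} found a non-trivial finitely presented group which maps onto its square. In \cite{T}, a finitely generated example with property (T) is obtained from a finitely generated ring isomorphic to its square. We also go through rings, and the point is to make the ring finitely presented.

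\begin{lemma}\label{ring}
There is a finitely presented unital ring $R$, containing $\Z$, such that $R\simeq R\times R$.
\end{lemma}

\begin{demo}
Below, $\{k,l,m\}=\{1,2,3\}$ and $i,j\in\{0,1\}$, and $\delta_{ij}$ is the Kronecker symbol. The ring $R$ has generators $a_k,b_k,s_{ki},t_{ki}$, said to be of color $k$, and three more generators $p_{kl}=p_{lk}$. The relations are:
\begin{itemize}
\item[(R1)] generators of different colors commute, and $p_{kl}$ commutes with those of color $m$;
\item[(R2)] $s_{ki}t_{kj}=\delta_{ij}$ and $t_{k0}s_{k0}+t_{k1}s_{k1}=1$ (Leavitt's relations), and $a_kb_k=1$;
\item[(R3)] $p_{kl}=\sum_it_{ki}t_{li}\,p_{kl}\,s_{ki}s_{li}$;
\item[(R4)] $a_ka_lp_{kl}=a_ka_l$ and $p_{kl}b_kb_l=b_kb_l$.
\end{itemize}

\emph{A representation.} Let $\Sigma$ be the set of infinite binary sequences with finitely many $1$'s, and let $\mathbf0$ be the zero sequence. Fix a bijection $\kappa:\Sigma\times\mathbb N\to\mathbb N$, and let $V$ be the free abelian group on $\Sigma\times\mathbb N$. Let $t_i$ prefix the digit $i$ to the $\Sigma$-coordinate. Let $s_i$ remove an initial digit $i$, and kill the basis vectors which start with the other digit. Put $b(\xi,n)=(\mathbf0,\kappa(\xi,n))$, $a(\mathbf0,n)=\kappa^{-1}(n)$, and $a(\xi,n)=0$ for $\xi\neq\mathbf0$.

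On $V^{\otimes3}$, let color $k$ act by these operators on the $k$-th factor. Let $p_{kl}$ fix the basis vectors whose $k$-th and $l$-th $\Sigma$-coordinates agree, and kill the others. The relations (R1)--(R4) hold, so $\Z$ embeds in $R$.

\emph{Two central idempotents.} From (R1)--(R3) we get
\begin{equation}\label{p}
p_{kl}\,t_{ki}t_{lj}=\delta_{ij}\,t_{ki}t_{li}\,p_{kl},\qquad s_{ki}s_{lj}\,p_{kl}=\delta_{ij}\,p_{kl}\,s_{ki}s_{li}.
\end{equation}
By (R4), it follows that $a_ka_lt_{ki}t_{lj}=0$ and $s_{ki}s_{lj}b_kb_l=0$ for $i\neq j$. Put $c_{ki}=a_kt_{ki}s_{ki}b_k$, so that $c_{k0}+c_{k1}=1$. For $i\neq j$ we obtain
\begin{equation}\label{c}
a_kt_{ki}\,c_{lj}=0,\qquad c_{lj}\,s_{ki}b_k=0,\qquad c_{ki}c_{lj}=0.
\end{equation}
Hence $c_{ki}=c_{ki}c_{li}=c_{li}$. So $c_i=c_{ki}$ is an idempotent which does not depend on $k$. Every generator commutes with all the generators of some color, so $c_i$ is central. Thus $R\simeq R_0\times R_1$, where $R_i=R/(1-c_i)$.

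\emph{Each $R_i$ is isomorphic to $R$.} By (\ref{c}) and (R2), we have $a_k=a_kt_{ki}s_{ki}$ and $b_k=t_{ki}s_{ki}b_k$ in $R_i$. Consider the substitutions
$$f:\ a_k\mapsto a_ks_{ki},\ \ b_k\mapsto t_{ki}b_k,\qquad\qquad g:\ a_k\mapsto a_kt_{ki},\ \ b_k\mapsto s_{ki}b_k,$$
which fix the other generators. Both preserve (R1), (R3) and Leavitt's relations, and both preserve (R4) by (\ref{p}). Moreover $f(a_kb_k)=1$, $f(c_i)=1$ and $g(a_kb_k)=c_i$. So they define homomorphisms $f:R_i\to R$ and $g:R\to R_i$. These are mutually inverse, by $s_{ki}t_{ki}=1$ and the two identities in $R_i$ just noted.
\end{demo}

The Steinberg group $\St_4(\Lambda)$ of a ring $\Lambda$ has generators $x_{ij}(r)$, for $1\leq i\neq j\leq4$ and $r\in\Lambda$. The relations say that $x_{ij}$ is additive in $r$, that $[x_{ij}(r),x_{jk}(r')]=x_{ik}(rr')$ for $i\neq k$, and that $x_{ij}(r)$ commutes with $x_{kl}(r')$ when $j\neq k$ and $i\neq l$. This group is perfect, and it maps onto the elementary group $E_4(\Lambda)$. By a theorem of Krsti\'c and McCool \cite[Theorem 3]{KM}, it is finitely presented whenever $\Lambda$ is a finitely presented unital ring.

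\begin{proposition}\label{square}
Let $\Lambda=R[X_1,X_2,X_3]$, and let $\Gamma=SL_3(\Z)$ act on it by linear substitutions. The group $L=\St_4(\Lambda)$ is non-trivial and finitely presented, and there is a $\Gamma$-equivariant isomorphism $L\simeq L\times L$. No non-trivial element of $\Gamma$ acts on $L$ as an inner automorphism.
\end{proposition}

\begin{demo}
The ring $\Lambda$ is non-zero and finitely presented, and $\Lambda\simeq\Lambda\times\Lambda$ equivariantly. It remains to see that the natural map $\St_4(\Lambda_1\times\Lambda_2)\to\St_4(\Lambda_1)\times\St_4(\Lambda_2)$ is an isomorphism. The inclusions of $\Lambda_1$ and $\Lambda_2$ give an inverse, provided that $x_{ij}(r_1)$ commutes with $x_{kl}(r_2)$ for $r_1\in\Lambda_1$ and $r_2\in\Lambda_2$. For $(k,l)\neq(j,i)$ this follows from the relations, as $r_1r_2=r_2r_1=0$. The remaining case follows by writing $x_{ji}(r_2)=[x_{jk}(r_2),x_{ki}(1_{\Lambda_2})]$ with $k\neq i,j$.

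If $\gamma\in\Gamma$ acts as an inner automorphism, some $M\in E_4(\Lambda)$ conjugates each $e_{ij}(r)$ to $e_{ij}(\gamma r)$. Taking $r=1$ shows that $M$ is scalar. Then $\gamma$ fixes the central elements $X_1,X_2,X_3$, so $\gamma=1$.
\end{demo}

We can now prove point 2 of theorem \ref{counter}. Let $K=L\rtimes\Gamma\simeq(L\times L)\rtimes\Gamma$. The first of the two factors is a normal subgroup $L_1\simeq L$ of $K$, and $K/L_1\simeq K$. The group $G=L\times K$ is finitely presented and perfect. Its normal subgroup $N=L\times L_1$ is isomorphic to $L$, and $G/N\simeq K$. So $G\simeq N\times G/N$. Every element of $NC_G(N)$ acts on $L_1$ as an inner automorphism, and so maps trivially to $\Gamma$. Hence $NC_G(N)$ has infinite index.

\subsection{What remains open}

\begin{enumerate}
\item We do not know whether theorem \ref{main} holds for finitely generated narrow groups which are not residually finite.
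\item We do not know whether a counter-example can be finitely presented, residually finite and centerless at once. By theorem \ref{finite}, such a group would not be a product of finitely many indecomposable groups.
\end{enumerate}

\renewcommand{\refname}{\normalsize\mdseries BIBLIOGRAPHY:}
\end{document}
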